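\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Optimal multiparameter sweepouts]{Optimal multiparameter sweepouts and the three simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed Riemannian surface the homology of the space of simple closed curves of length less than $L$ is a direct summand of the $O(2)$-equivariant homology of the space of all closed curves of length less than $L$, both taken relative to short curves. On a $2$-sphere, we show that a sweepout with any number of parameters can be replaced by a sweepout by simple curves with the same bound on length.

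As a result, all three Lusternik--Schnirelmann values can be computed by min-max over arbitrary closed curves, and they do not increase under $1$-Lipschitz maps of odd degree. This extends the one-parameter theory of Chambers and Liokumovich. It also yields a proof of the theorem of the three geodesics that uses no shortening process for embedded curves.
\end{abstract}

\maketitle

\section{Introduction}

A smooth closed curve on a Riemannian $2$-sphere $(S^2,g)$ determines a checkerboard colouring of its complement, unique up to exchanging the colours. Let $\{\gamma_x\}_{x\in X}$ be a continuous family of such curves over a finite polyhedron $X$. We do not require base points or orientations, so the domains of the curves form a circle bundle over $X$ with structure group $O(2)$. Suppose that over a subpolyhedron $X_0$ the curves have length less than a small fixed number $\eps$. The two colourings form a double cover of $X$. It is trivialized over $X_0$, where one of the colours occupies a small area, and so it defines a class $\alpha\in H^1(X,X_0;\Z_2)$. As in the theory of cycles \cite{Gu}, we call the family a \emph{$p$-sweepout} if $\alpha^p\ne0$. The round circles form a $p$-sweepout for $p=1,2,3$.

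For these values of $p$ put
$$W_p(S^2,g)=\inf_{\{\gamma_x\}}\ \sup_{x\in X}\ \length(\gamma_x),$$
where $\{\gamma_x\}$ ranges over all $p$-sweepouts. Allowing only families of simple curves gives numbers $\ell_p(S^2,g)\ge W_p(S^2,g)$. These are the min-max values of Lusternik and Schnirelmann \cite{LS} (see \cite{MS} for a modern account).

Birkhoff's method \cite{Bir} applies directly to $W_p$ and produces a closed geodesic, but it says nothing about self-intersections. For $\ell_p$ one needs a way to shorten families of curves while keeping them simple. The construction of such a process in \cite{LS} had a gap, which was addressed decades later by several authors, including Ballmann \cite{Bal}, Grayson \cite{Gr}, and Hass and Scott \cite{HS}.

Freedman asked whether min-max over arbitrary closed curves already produces an embedded geodesic. Chambers and Liokumovich \cite{CL2} showed that it does for one-parameter sweepouts. They used their earlier work \cite{CL1} on turning homotopies into isotopies, and in \cite[Section 5]{CL3} they raised the problem of finding parametric versions of their results. We prove that all three geodesics can be obtained in the way Freedman proposed.

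\begin{theorem}\label{thm:three}
For every Riemannian $2$-sphere and $p=1,2,3$ we have $W_p=\ell_p$, and this number is the length of a simple closed geodesic. If $W_p=W_{p+1}$ for $p=1$ or $2$, then there are infinitely many simple closed geodesics of that length.
\end{theorem}

The new assertion is the equality $W_p=\ell_p$. The rest could then be deduced from the Lusternik--Schnirelmann theorem, but we prove it directly, and the only shortening process we use is the gradient flow of the energy on the free loop space. The equality is a consequence of the following result.

\begin{theorem}\label{thm:sweepout}
If $(S^2,g)$ has a $p$-sweepout by closed curves of length less than $L$, then it has a $p$-sweepout by simple closed curves of length less than $L$.
\end{theorem}

The new sweepout may have a different parameter space. Since simple curves can be parametrized with constant speed, the same statement holds for energy. The theorem fails for sweepouts by arbitrary $1$-cycles, already for $p=1$, as a sphere with three long thin spikes shows (see \cite{Sa}).

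Behind both theorems is a statement about all surfaces, all degrees and all coefficients. Let $M$ be a closed Riemannian surface, not necessarily orientable. Let $\Lambda$ be the space of smooth maps $S^1\to M$, with the usual action of $G=O(2)$, and let $\Pi$ be the space of unparametrized smooth simple closed curves. A superscript $L$ denotes the subspace of curves of length less than $L$. The constant speed parametrizations of simple curves form a principal $G$-bundle $\widetilde\Pi\subset\Lambda$ over $\Pi$. Hence there is a natural map $\iota$ from the homology of $\Pi$ to the equivariant homology of $\Lambda$.

\begin{theorem}\label{thm:main}
For every abelian group $\Gamma$ and all $0<a<b\le\infty$, the map
$$\iota:H_*(\Pi^b,\Pi^a;\Gamma)\longrightarrow H^G_*(\Lambda^b,\Lambda^a;\Gamma)$$
has a left inverse $T$, which commutes with the maps induced by increasing $a$ and $b$. For $\Gamma=\Z_2$ the same is true with $a=0$ allowed.
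\end{theorem}

In particular, a cycle of simple curves that bounds among curves of length less than $L$ also bounds among simple curves of length less than $L$, modulo short curves. In degree $0$, with $\Gamma=\Z_2$ and $a=0$, this is the isotopy theorem of \cite{CL1} for unoriented curves. In higher degrees, the closest earlier result we know is local. It shows that the Lusternik--Schnirelmann geodesics have nontrivial local homology in the free loop space, under a finiteness assumption \cite{DMMS}.

We now describe the construction of $T$. Suppose that $\gamma$ has $m$ transverse double points and no other singularities. There are $2^m$ ways of smoothing them, and each produces a union $s$ of $|s|$ disjoint simple closed curves. We assign to $\gamma$ the formal sum
\begin{equation}\label{eq:intro}
(-1)^m\sum_s\ (-2)^{|s|-1}\sum_{z\text{ a component of }s}[z].
\end{equation}
Modulo $2$ only the connected smoothings remain. These are the \emph{redrawings} of \cite{CL1,CL2}, where a parity argument is used to follow them through each Reidemeister move. The integer weights come from Penrose's binor identity \cite{Pe}, that is, from the Kauffman bracket \cite{Ka} at $A=-1$.

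With many parameters the singularities can no longer be treated one type at a time. We enclose them in small discs and record only how the curve pairs up the points where it enters each disc. This information suffices to define the sum \eqref{eq:intro}. The space of ways to realize a pairing by disjoint arcs in a disc is contractible, even under a bound on length, so no further choices arise in families. The local constructions are then assembled by a homotopy colimit over configurations of discs, an idea familiar from blob homology \cite{MW}.

The \emph{level} of a homology class, taken relative to curves of length less than $\eps$, is the infimum of those $L$ for which it has a representative consisting of curves of length less than $L$. Our next result includes a statement in rational $S^1$-equivariant homology, a standard setting for the closed geodesic problem \cite{Hi}.

\begin{corollary}\label{cor:levels}
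Let $M$ be orientable and let $x\in H_*(\Pi,\Pi^\eps;\Gamma)$ be nonzero. Then $x$ and $\iota(x)$ have the same level, and it is the length of a simple closed geodesic. For $M=S^2$, the level of the class in $H_3^{S^1}(\Lambda,\Lambda^\eps;\Q)$ defined by the oriented round circles is the length of a simple closed geodesic.
\end{corollary}

A map between spheres need not take simple curves to simple curves, so the definition of $\ell_p$ gives no information about its behaviour under maps. Theorem \ref{thm:sweepout} does.

\begin{corollary}\label{cor:lipschitz}
If $f:(S^2,g)\to(S^2,h)$ is a smooth $\lambda$-Lipschitz map of odd degree, then $\ell_p(S^2,h)\le\lambda\,\ell_p(S^2,g)$ for $p=1,2,3$.
\end{corollary}

Freedman's question was motivated by the analogous problem for $2$-spheres in a homotopy $3$-sphere (see \cite{CL2}). We do not know whether Theorem \ref{thm:sweepout} has an analogue for the area of $2$-spheres in a Riemannian $3$-sphere, even for $p=1$.

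Section \ref{sec:generic} contains preliminaries on generic curves and on pairings. In Section \ref{sec:surgery} we carry out the local construction. Theorems \ref{thm:main} and \ref{thm:sweepout} are proved in Section \ref{sec:proof}, and the remaining results in Section \ref{sec:applications}.

\section{Generic curves and matchings}\label{sec:generic}

All spaces of smooth curves carry the $C^\infty$ topology, and ``simple'' means smoothly embedded. For a $G$-space $Y$ we write $Y_G=Y\times_G EG$, so that $H^G_*(Y)=H_*(Y_G)$. An equivariant map that is a weak homotopy equivalence induces a weak equivalence of these spaces. The projection $(\widetilde\Pi^L)_G\to\Pi^L$ is also a weak equivalence.

Fix $\eps>0$ so small that the following holds. Every ball of radius at most $2\eps$ is a convex embedded disc of area less than half that of $M$, and in polar coordinates on it the metric $dr^2+J(r,\theta)^2d\theta^2$ satisfies $r\,\partial_rJ\ge J/2$. Then $J$ increases with $r$, and for $0<s\le1$ the homothety $(r,\theta)\mapsto(sr,\theta)$ multiplies lengths by at most $\sqrt s$.

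Let $\Pi_\circ\subset\Pi$ be the set of curves of diameter less than $\eps$.

\begin{lemma}\label{lem:small}
For $0<a<b\le\infty$ the inclusion $\Pi^a_\circ\to\Pi^b_\circ$ is a weak equivalence.
\end{lemma}

\begin{proof}
It suffices to prove this for the $G$-bundles of constant speed parametrizations. Apply to $\gamma$ the homothety with centre $\gamma(0)$ and ratio $s$, and reparametrize. This keeps $\gamma$ simple and increases neither its length nor its diameter. As $s$ decreases, it moves any compact family into the set of curves of length less than $a$.
\end{proof}

Since $\Pi^{2\eps}\subset\Pi_\circ$, we have $H_*(\Pi^b,\Pi^a)=0$ for $0<a<b\le2\eps$. Thus $\ell_p$ does not depend on $\eps$, and every nonzero class in $H_*(\Pi,\Pi^\eps;\Gamma)$ has level at least $2\eps$.

\subsection{Generic families}

Call $\gamma\in\Lambda$ \emph{tame} if $\gamma'$ has finitely many zeros, and if only finitely many points of $M$ have the form $\gamma(t)=\gamma(u)$ with $t\neq u$ and with $\gamma'(t),\gamma'(u)$ linearly dependent. The tame curves form a $G$-invariant subspace $\cT\subset\Lambda$ containing $\widetilde\Pi$.

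\begin{lemma}\label{lem:tame}
The inclusion $\cT^L\to\Lambda^L$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $\Delta$ be a closed $k$-ball, $k\geq 0$, and let $F:(\Delta,\partial\Delta)\to(\Lambda^L,\cT^L)$ be continuous. Consider the continuous maps $\Delta\to\Lambda$ that agree with $F$ on $\partial\Delta$ and are jointly smooth on $\inte\Delta\times S^1$. Give this set the topology of uniform convergence in $\Lambda$ together with local $C^\infty$ convergence on $\inte\Delta\times S^1$. It is then completely metrizable. It contains maps uniformly close to $F$, obtained by smoothing in the parameter on a scale that tends to $0$ at $\partial\Delta$.

For such a map $x\mapsto\gamma_x$, consider the following two events at a point $x\in\inte\Delta$.
\begin{enumerate}
\item The derivative $\gamma_x'$ vanishes at $k+1$ distinct points.
\item There are distinct points $t_0,u_0,\dots,t_k,u_k$ such that, for every $j$, we have $\gamma_x(t_j)=\gamma_x(u_j)$ and the two velocities are linearly dependent.
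\end{enumerate}
The first is a closed condition of codimension $2k+2$ on $2k+1$ variables. The second is a closed stratified condition of codimension $3k+3$ on $3k+2$ variables. By multijet transversality \cite{GG} and a cutoff in $x$, the maps that avoid both events over a given compact set of the variables form an open dense set. By Baire's theorem, the maps that avoid them everywhere are dense. Such a map takes values in $\cT$. If it is close enough to $F$, interpolation along short geodesics is a homotopy to $F$ in $\Lambda^L$, fixed on $\partial\Delta$.
\end{proof}

The \emph{singular set} $\Sigma(\gamma)\subset M$ consists of the multiple points of $\gamma$ and the images of the zeros of $\gamma'$.

\begin{lemma}\label{lem:singular}
If $\gamma$ is tame, then $\Sigma(\gamma)$ is compact and all but finitely many of its points are isolated. In particular it is countable.
\end{lemma}

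\begin{proof}
A point outside $\Sigma(\gamma)$ has no preimage, or a single preimage at which $\gamma'\ne0$. The same then holds for nearby points, so $\Sigma(\gamma)$ is closed. Now let $q\in\Sigma(\gamma)$ be different from the finitely many exceptional points in the definition of tameness. At each preimage of $q$ we have $\gamma'\neq0$, so there are finitely many preimages. The corresponding branches are pairwise transverse, and so near $q$ they meet only at $q$.
\end{proof}

\subsection{Matchings and the three-term relation}

Let $B$ be a finite set with an even number of elements. A \emph{matching} of $B$ is a partition into pairs. Let $V(B)$ be the abelian group generated by the matchings of $B$, subject to the relations
\begin{equation}\label{eq:binor}
(ab|cd)+(ac|bd)+(ad|bc)=0.
\end{equation}
Here the three matchings pair up four points $a,b,c,d$ as indicated and agree on all other points. Note that $V(\emptyset)=\Z$. If $B$ lies on a circle, a matching is \emph{noncrossing} if it can be realized by disjoint arcs in the disc.

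The next two lemmas are classical \cite{RTW,Pe}. We include their short proofs.

\begin{lemma}\label{lem:basis}
If $B$ lies on a circle, then the noncrossing matchings form a basis of $V(B)$.
\end{lemma}

\begin{proof}
Draw the pairs as chords of a round disc. Replacing two crossing chords by either of the other two pairings of their ends reduces the total length. Hence the noncrossing matchings span $V(B)$.

Number the points in cyclic order, and send a matching to the corresponding term $\pm\prod(x_a-x_b)$ of the Pfaffian of the skew-symmetric matrix $(x_a-x_b)_{a,b\in B}$. The left side of \eqref{eq:binor} goes to a multiple of the Pfaffian of a $4\times4$ principal submatrix. This vanishes because the matrix has rank at most $2$. We therefore have a homomorphism from $V(B)$ to a polynomial ring. In the lexicographic order, the leading monomial of the image of a matching is the product of the $x_a$ over the smaller elements $a$ of its pairs. A noncrossing matching is determined by these elements, so the images of the noncrossing matchings are independent.
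\end{proof}

Let $B,B_1,\dots,B_m$ be disjoint finite sets of even size. A \emph{wiring} is a matching of their union. Given a wiring and a tuple $\mu=(\mu_1,\dots,\mu_m)$ of matchings of the sets $B_j$, the wires and the pairs of $\mu$ together form paths with ends in $B$ and some number $k(\mu)$ of cycles. The paths define a matching $\overline\mu$ of $B$.

\begin{lemma}\label{lem:wiring}
For any wiring, the rule $\mu\mapsto(-2)^{k(\mu)}\,\overline\mu$ defines a homomorphism $V(B_1)\otimes\dots\otimes V(B_m)\to V(B)$.
\end{lemma}

\begin{proof}
Fix all pairs except those involving four points $a,b,c,d\in B_j$, and follow the paths that start along the wires at these points. If all four paths end in $B$, then \eqref{eq:binor} goes to a multiple of a relation of the same form. If exactly two of the points are joined to each other, the three terms give the same matching of $B$, with coefficients proportional to $-2,1,1$. If the four points are joined in two pairs, the coefficients are proportional to $4,-2,-2$. In each case the sum is zero.
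\end{proof}

\section{Surgery on families of curves}\label{sec:surgery}

In this section we cover $\cT$ by open sets and associate a formal sum of simple curves to each of them. Propositions \ref{prop:contractible} and \ref{prop:compatible} are the two facts needed to patch these sums together.

\subsection{The ordered set of charts}

\begin{definition}\label{def:chart}
A \emph{chart} $c$ consists of the following data.
\begin{enumerate}
\item Finitely many disjoint closed metric balls $D_i$ of radii $r_i<\eps/2$, called \emph{discs}. Their union is denoted by $D$.
\item Finitely many disjoint \emph{bands}. A band is a smooth embedding of $[0,1]\times[-1,1]$ in $M\setminus\inte D$ that meets $\partial D$ exactly in its two \emph{ends} $\{0,1\}\times[-1,1]$, and whose cross-sections $\{t\}\times[-1,1]$ have diameter less than $\eps$. The set $B_i$ of ends lying on $\partial D_i$ must be nonempty for each $i$.
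\item A tuple $\pi=(\pi_i)$ of matchings of the sets $B_i$.
\item A number $\delta\in(0,1)$.
\end{enumerate}
An \emph{admissible system} is a union of one arc in each band, each arc being the graph of a smooth function $f$ on $[0,1]$ with $|f|,|f'|<\delta$.

We also allow charts with no discs. Such a chart has a single closed band, which is a tubular neighbourhood of a simple closed curve with cross-sections of diameter less than $\eps$. Its admissible systems are the graphs of sections of $C^1$ norm less than $\delta$.
\end{definition}

Let $U_c$ be the set of tame curves $\gamma$ with the following properties: $\gamma$ is transverse to $\partial D$, it maps $\gamma^{-1}(M\setminus\inte D)$ diffeomorphically onto an admissible system, and its arcs in each $D_i$ join the ends according to $\pi_i$. This is a $G$-invariant open subset of $\cT$. We only consider charts for which it is nonempty.

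Put $N(c)=\sum_i|B_i|\,r_i$, and define the \emph{weight} of $c$ by
$$w(c)=4N(c)+\sup\{\length(A): A\text{ is an admissible system}\}.$$
Let $P^L$ be the set of charts of weight less than $L$.

For charts $c'$ and $c$, with unions of discs $D'$ and $D$, we write $c'\le c$ if $c'=c$ or if the following three conditions hold.
\begin{enumerate}[(i)]
\item $D'\subset\inte D$.
\item Every admissible system of $c'$ is transverse to $\partial D$, and its part outside $\inte D$ is an admissible system of $c$.
\item $U_{c'}\subset U_c$.
\end{enumerate}
This relation is reflexive and transitive. We call a set with such a relation \emph{directed} if it is nonempty and any two of its elements have a common lower bound in it.

\begin{lemma}\label{lem:directed}
For every $\gamma\in\cT^L$ the set $\{c\in P^L:\gamma\in U_c\}$ is directed. If $\gamma$ is simple, then the subset of charts with no discs is also directed.
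\end{lemma}

\begin{proof}
Let $c_1,c_2$ be in the set, and let $O$ be the intersection of the interiors of their unions of discs. Then $\Sigma(\gamma)\subset O$. (To prove nonemptiness, take $O=M$.) We construct a lower bound $c$. If $\gamma$ is simple, we use no discs. Otherwise we choose them as follows.

For $q\in M$ let $n(q,r)$ be the number of $t\in S^1$ with $d(\gamma(t),q)=r$. By the coarea inequality, $\int_\rho^{2\rho}n(q,r)\,dr$ is at most the length of the part of $\gamma$ at distance between $\rho$ and $2\rho$ from $q$. This length tends to $0$ with $\rho$. By Sard's theorem and Lemma \ref{lem:singular}, for almost every small $r$ the circle of radius $r$ about $q$ is transverse to $\gamma$ and misses $\Sigma(\gamma)$. So there are such radii for which both $r$ and $r\,n(q,r)$ are arbitrarily small.

Choose disjoint discs of this kind in $O$ about the finitely many nonisolated points of $\Sigma(\gamma)$. Only finitely many points of $\Sigma(\gamma)$ lie outside these discs, and we choose further disjoint discs of the same kind about them. We can arrange that no disc contains $\gamma$ and that $\length(\gamma)+4N(c)<L$.

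Outside the interiors of the discs, $\gamma$ is a finite union of disjoint embedded arcs, or a simple closed curve. Take thin bands with these as their cores, and let $\pi$ be the tuple of matchings defined by $\gamma$. Then $\gamma\in U_c$. If $\delta$ is small, every admissible system is $C^1$-close to the union of the cores. Hence $w(c)<L$, and condition (ii) holds for $c\le c_j$, since it is a $C^1$-open condition satisfied by the cores. Moreover, all admissible systems of $c$ join the ends of $c$ and the ends of $c_j$ in the same pattern. Thus every curve in $U_c$ induces the same matchings in the discs of $c_j$ as $\gamma$ does, which gives (iii).
\end{proof}

\subsection{Spaces of redrawings}

Let $E_c$ be the set of curves $\sigma\in\Pi$ that are transverse to $\partial D$ and for which $\sigma\setminus\inte D$ is a union of some of the components of an admissible system. We call these curves the \emph{redrawings} of $c$. Let $O_c\subset E_c$ consist of the redrawings that use no band, and so lie inside a disc. Let $F_c\subset E_c$ consist of those that use every band. If $c'\le c$, then
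$$E_{c'}\subset E_c,\qquad O_{c'}\subset O_c,\qquad F_{c'}\subset F_c.$$

The \emph{type} of $\sigma\in E_c\setminus O_c$ is the set of bands it uses, together with the noncrossing matchings of their ends that it defines in the discs. The set $O_c$, and the set of redrawings of any one type, are open and closed in $E_c$. Let $R_c$ be the free abelian group generated by the types.

\begin{proposition}\label{prop:contractible}
If $w(c)<L$, then the redrawings of any given type that have length less than $L$ form a weakly contractible space. Consequently $H_*(E_c^L,O_c^L)$ is equal to $R_c$ in degree $0$ and vanishes in all other degrees.
\end{proposition}

\begin{proof}
If $c$ has no discs, then $E_c^L=E_c$ is a convex set of sections. Assume that $c$ has discs, and let $Y$ be the space of all redrawings of the given type.

By isotopy extension \cite{Pa1}, the map $\sigma\mapsto\sigma\setminus\inte D$ is a fibration of $Y$ over a convex set of tuples of functions. The fibre is a product over the discs. Each factor is the space of systems of disjoint arcs in a disc that realize a given noncrossing matching and have prescribed endpoints and jets at the endpoints. These spaces are weakly contractible, by Smale's theorem that the group of diffeomorphisms of the disc relative to its boundary is contractible (\cite{Sm}; see also \cite{Gra}). So $Y$ is weakly contractible.

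It remains to show that any compact set $K\subset Y$ can be deformed in $Y$ into $Y^L$, in such a way that $K\cap Y^L$ stays in $Y^L$.

By transversality and compactness we can choose $\rho_i<r_i$ with the following property. Every $\sigma\in K$ meets the collar $\{\rho_i\le r\le r_i\}$ of $D_i$ in at most $|B_i|$ arcs, each of which has length at most $r_i$ and is monotone in $r$. Choose a smooth function $\psi_i\geq0$ on $[0,r_i]$ that equals $r$ on $[0,\rho_i]$, vanishes near $r_i$, satisfies $\psi_i'\le1$, and is first nondecreasing and then nonincreasing. The negative part of $\psi_i'$ has integral at most $r_i$. For $0<s\le1$ define a diffeomorphism $\phi_s$ of $M$ by
$$\phi_s(r,\theta)=\bigl(r-(1-s)\psi_i(r),\,\theta\bigr)\quad\text{on }D_i,$$
and by the identity outside $D$. It preserves $Y$, and $\phi_1$ is the identity.

Write $N=N(c)$. For $\sigma\in K$ let $\lambda$ be the length of the part of $\sigma$ in the smaller discs $\{r\le\rho_i\}$. There $\phi_s$ is a homothety, so the image of this part has length at most $\sqrt s\,\lambda$. In a collar, $\phi_s$ does not stretch the angular direction, and it stretches the radial direction by at most $1+(1-s)\max(-\psi_i',0)$. The total length of the arcs in the collars therefore grows by at most $(1-s)N$. This gives two estimates:
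\begin{align}
\length(\phi_s\sigma)&\le\length(\sigma)-(1-\sqrt s)\lambda+(1-s)N,\label{eq:first}\\
\length(\phi_s\sigma)&\le\length(\sigma\setminus D)+2N+\sqrt s\,\lambda.\label{eq:second}
\end{align}
If $\lambda\ge2N$, then \eqref{eq:first} and the inequality $1-s\le2(1-\sqrt s)$ show that $\length(\phi_s\sigma)\le\length(\sigma)$. If $\sqrt s\,\lambda\le2N$, then \eqref{eq:second} shows that $\length(\phi_s\sigma)\le w(c)<L$. For each $\sigma$ and $s$ at least one of these cases occurs, so $K\cap Y^L$ stays in $Y^L$. For small $s$ the second case occurs for all $\sigma\in K$.
\end{proof}

In particular $R_c=H_0(E_c,O_c)$, so inclusion induces a homomorphism $R_{c'}\to R_c$ whenever $c'\le c$.

\subsection{The weighted sum of redrawings}

Let $\mu=(\mu_i)$ be a tuple of noncrossing matchings of the sets $B_i$. The bands and the pairs of $\mu$ form some number $|\mu|\geq 1$ of cycles. Each cycle $z$ is a type, and so defines a generator $[z]\in R_c$. By Lemma \ref{lem:basis} there are unique integers $a_c(\mu)$ such that
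$$\pi=\sum_{\mu\text{ noncrossing}}a_c(\mu)\,\mu\qquad\text{in }\bigotimes_iV(B_i).$$
Define
$$\Theta(\mu)=(-2)^{|\mu|-1}\sum_{z\text{ a cycle of }\mu}[z],\qquad\qquad\tau_c=\sum_\mu a_c(\mu)\,\Theta(\mu)\in R_c.$$
If $c$ has no discs, the only tuple is the empty one. It has one cycle, and $\tau_c$ is the generator of $R_c=\Z$. If each disc contains just two strands, which cross, then $\tau_c$ is the sum \eqref{eq:intro}.

\begin{proposition}\label{prop:compatible}
If $c'\le c$, then the homomorphism $R_{c'}\to R_c$ takes $\tau_{c'}$ to $\tau_c$. Modulo $2$, the element $\tau_c$ is the sum of an odd number of types, each of which uses every band.
\end{proposition}

\begin{proof}
Both claims are clear if $c$ has no discs, so assume that it has some.

Let $c'\le c$ with $c'\ne c$. Inside a disc $D_i$ of $c$, an admissible system of $c'$ consists of disjoint arcs. They form a wiring between $B_i$ and the sets of ends of those discs of $c'$ that lie in $D_i$. By Lemma \ref{lem:wiring}, these wirings together define a homomorphism
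$$\bigotimes_jV(B'_j)\to\bigotimes_iV(B_i),\qquad\nu\mapsto(-2)^{k(\nu)}\,\overline\nu,$$
where $k(\nu)$ is the number of cycles of $\nu$ contained in $D$.

A curve in $U_{c'}$ is a single loop that leaves $D$ and belongs to $U_c$. Hence the tuple $\pi'$ of the chart $c'$ is mapped to $\pi$, with coefficient $1$. If $\nu$ is noncrossing, then $\overline\nu$ is realized by disjoint arcs and so is noncrossing. Uniqueness of the coefficients now gives
$$a_c(\mu)=\sum_{\nu:\ \overline\nu=\mu}(-2)^{k(\nu)}a_{c'}(\nu).$$
For noncrossing $\nu$, the $k(\nu)$ cycles contained in $D$ correspond to curves in $O_c$, and so they vanish in $R_c$. The other cycles of $\nu$ correspond bijectively to the cycles of $\overline\nu$. Therefore $\Theta(\nu)$ is mapped to $(-2)^{k(\nu)}\Theta(\overline\nu)$. The first claim follows by summing over $\nu$.

Modulo $2$ only the tuples with $|\mu|=1$ contribute to $\tau_c$, and the cycle of such a tuple uses every band. Apply Lemma \ref{lem:wiring} with $B=\emptyset$ to the wiring formed by the bands of $c$. Since $\pi$ has one cycle, we obtain $-2=\sum_\mu a_c(\mu)(-2)^{|\mu|}$. Dividing by $-2$ shows that $\sum_{|\mu|=1}a_c(\mu)$ is odd.
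\end{proof}

\section{Proofs of Theorems \ref*{thm:main} and \ref*{thm:sweepout}}\label{sec:proof}

\subsection{Patching chains}

We write $C(Y)$ for the singular chain complex of $Y$. Let $P$ be a set with a reflexive and transitive relation, and let $c\mapsto K_c$ be a functor from $P$ to nonnegatively graded chain complexes. Its \emph{homotopy colimit} $\cB(P;K_c)$ is the total complex of the simplicial chain complex
$$n\mapsto\bigoplus_{c_0\le\dots\le c_n}K_{c_0}.$$
A compatible family of maps $K_c\to K$ induces a map $\cB(P;K_c)\to K$. The construction is exact in the functor. If every $K_c$ has zero homology in degrees less than $k$, then so does $\cB(P;K_c)$. In particular, a natural map that is a quasi-isomorphism for every $c$ induces a quasi-isomorphism of homotopy colimits.

The following lemma is the homological form of \cite[Theorem A.3.1]{Lu}.

\begin{lemma}\label{lem:cover}
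Let $c\mapsto U_c$ be an order-preserving map from $P$ to the open subsets of a space $Y$. If $\{c:y\in U_c\}$ is directed for every $y\in Y$, then $\cB(P;C(U_c))\to C(Y)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We show by induction on $k$, for all such data at once, that the mapping cone has no homology in degrees less than $k$. This is trivial for $k=0$. Assume it for $k$.

For an open set $V\subset Y$, the sets $U_c\cap V$ satisfy the hypothesis. Let $h_*(V)$ be the homology of the corresponding cone. These groups have Mayer--Vietoris sequences and commute with directed unions. Since $h_{k-1}$ vanishes, $h_k(Y)$ is generated by the images of the groups $h_k(U_d)$, $d\in P$. So we may assume that $Y=U_d$.

Let $Q=\{e\in P:e\le d\}$ and $Q_c=\{e\in Q:e\le c\}$. Since $Q$ has a largest element, the composition
$$\cB(Q;C(U_e))\to\cB(P;C(U_c))\to C(Y)$$
is a quasi-isomorphism. Hence the cone of the second map has the homology of the cone of the first, shifted up by one degree. By transitivity of homotopy colimits, the first map is equivalent to the homotopy colimit over $c\in P$ of the maps $\cB(Q_c;C(U_e))\to C(U_c)$. The sets $U_e$, $e\in Q_c$, satisfy the hypothesis as subsets of $U_c$. By induction, the cone of the first map therefore has no homology in degrees less than $k$. Thus $h_k(Y)=0$.
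\end{proof}

\subsection{Construction of the left inverse}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $0<L\le\infty$ consider the chain maps
\begin{equation}\label{eq:zigzag}
\begin{split}
C(\Lambda^L_G)\ \xleftarrow{\ \simeq\ }\ \cB\bigl(P^L;C((U_c^L)_G)\bigr)\ &\xrightarrow{\ \tau\ }\ \cB(P^L;R_c)\\
&\xleftarrow{\ \simeq\ }\ \cB\bigl(P^L;C(E_c^L,O_c^L)\bigr)\ \longrightarrow\ C(\Pi^L,\Pi^L_\circ).
\end{split}
\end{equation}
The first map is induced by inclusions. It is a quasi-isomorphism by Lemmas \ref{lem:directed} and \ref{lem:cover}, applied to $\cT^L_G$, and by Lemma \ref{lem:tame}. The second sends each $0$-simplex of $(U_c^L)_G$ to $\tau_c$ and each simplex of positive dimension to $0$. It is natural in $c$ by Proposition \ref{prop:compatible}. The third sends a $0$-simplex to its type and the other simplices to $0$. It is a quasi-isomorphism by Proposition \ref{prop:contractible}. The fourth is induced by inclusions; note that $O_c\subset\Pi_\circ$.

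For $a<b$, each complex in \eqref{eq:zigzag} with $L=a$ is spanned by part of the natural basis of the same complex with $L=b$. Pass to the quotients and tensor with $\Gamma$. The quotients are free, so the arrows pointing left remain quasi-isomorphisms. Before tensoring, the last quotient is
$$C(\Pi^b)\big/\bigl(C(\Pi^a)+C(\Pi^b_\circ)\bigr).$$
The projection of $C(\Pi^b,\Pi^a)$ onto it has kernel $C(\Pi^b_\circ,\Pi^a_\circ)$, which is acyclic by Lemma \ref{lem:small}. Hence \eqref{eq:zigzag} defines a homomorphism
$$T:H^G_*(\Lambda^b,\Lambda^a;\Gamma)\to H_*(\Pi^b,\Pi^a;\Gamma).$$
It is natural in $a$ and $b$ by construction.

To compute $T\circ\iota$, let $P_0^L\subset P^L$ be the set of charts with no discs. For such a chart $E_c$ is an open subset of $\Pi^L$, and the set $\widetilde E_c$ of constant speed parametrizations of its elements lies in $U_c^L$. By Lemmas \ref{lem:directed} and \ref{lem:cover}, the complex
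$$\cB\bigl(P_0^L;C((\widetilde E_c)_G)\bigr)$$
maps quasi-isomorphically to $C((\widetilde\Pi^L)_G)$, and hence to $C(\Pi^L)$. It maps to the second complex in \eqref{eq:zigzag} by inclusion, and the resulting map to $C(\Lambda_G^L)$ induces $\iota$. It maps to the fourth complex by forgetting parametrizations, and the resulting map to $C(\Pi^L,\Pi^L_\circ)$ is the quasi-isomorphism to $C(\Pi^L)$ followed by the projection. The two induced maps to the middle complex are equal, because $\tau_c$ is the only type when $c$ has no discs. All of this is compatible with changing $L$, so $T\circ\iota$ is the identity.

Finally, let $\Gamma=\Z_2$. By Proposition \ref{prop:compatible}, the reduction of $\tau_c$ lies in the subgroup $H_0(F_c;\Z_2)\subset R_c\otimes\Z_2$. So, with $\Z_2$ coefficients, we also have maps
\begin{equation}\label{eq:zigzag2}
\begin{split}
C(\Lambda^L_G)\ \xleftarrow{\ \simeq\ }\ \cB\bigl(P^L;C((U_c^L)_G)\bigr)\ &\xrightarrow{\ \tau\ }\ \cB(P^L;H_0(F_c))\\
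&\xleftarrow{\ \simeq\ }\ \cB\bigl(P^L;C(F_c^L)\bigr)\ \longrightarrow\ C(\Pi^L).
\end{split}
\end{equation}
By the same argument they define a left inverse of $\iota$ for all $a\ge0$. The diagram \eqref{eq:zigzag2} maps to \eqref{eq:zigzag}, so the two definitions agree for $a>0$.
\end{proof}

\subsection{The colouring class}\label{sec:colour}

Now let $M=S^2$. Let $\cM$ be the space of measurable subsets of $S^2$ modulo null sets, where the distance between two sets is the area of their symmetric difference. Let $\cZ$ be its quotient by complementation. Then $\cM\to\cZ$ is a double cover. Let $\cZ_\circ\subset\cZ$ be the homeomorphic image of the space of sets with less than half the total area. It is contractible, as one sees by intersecting with a shrinking family of round caps. The double cover thus defines a class $\alpha\in H^1(\cZ,\cZ_\circ;\Z_2)$.

For a rectifiable loop $\gamma$, give two points outside its image the same colour if $\gamma$ is null-homologous modulo $2$ in the complement of these two points. This defines an element $\chi(\gamma)\in\cZ$. A uniformly small change of $\gamma$ alters the colouring only near the image of $\gamma$, which has area zero. So $\chi$ is continuous. It is $G$-invariant, and it takes loops contained in a ball of radius $2\eps$ into $\cZ_\circ$. The class $\alpha$ of the introduction is the pullback of $\alpha$ by $\chi$.

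For example, the round circles $\{y:\langle v,y\rangle=t\}$, with $v\in S^2$ and $|t|\le t_0$ for some $t_0<1$ close to $1$, are parametrized by
\begin{equation}\label{eq:circles}
X=\bigl(S^2\times[-t_0,t_0]\bigr)\big/\,(v,t)\sim(-v,-t).
\end{equation}
Here $X/\partial X=\R P^3$, and the colourings give its universal cover. Hence $\alpha^3\ne0$ in $H^3(X,\partial X;\Z_2)$.

\begin{proposition}\label{prop:colour}
For $L>\eps$ we have $\chi_*\circ T=\chi_*$ as maps from $H_*^G(\Lambda^L,\Lambda^\eps;\Z_2)$ to $H_*(\cZ,\cZ_\circ;\Z_2)$.
\end{proposition}

\begin{proof}
For a chart $c$, let $|c|$ be the union of its discs and all its admissible systems. This is a thickened graph. Every curve in $U_c$ or $F_c$ runs once along each band, so all these curves are homologous modulo $2$ in $|c|$. They therefore define the same colouring of $S^2\setminus|c|$, up to exchanging the colours. Let $\cZ_c\subset\cZ$ consist of all elements that agree with this colouring outside $|c|$. Since $S^2\setminus|c|$ has positive area, $\cZ_c$ is homeomorphic to the space of measurable subsets of $|c|$, and so is contractible. If $c'\le c$, then $|c'|\subset|c|$ and $\cZ_{c'}\subset\cZ_c$.

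If $c\in P^\eps$, then $F_c$ contains a curve of length less than $\eps$, by Propositions \ref{prop:contractible} and \ref{prop:compatible}. This curve meets every disc and every cross-section of every band. Hence $|c|$ lies in a ball of radius $2\eps$, and $\cZ_c\subset\cZ_\circ$.

The map $\chi$ sends both the second and the fourth complex in \eqref{eq:zigzag2} to $\cB(P^L;C(\cZ_c))$. These three complexes, and the middle complex of \eqref{eq:zigzag2}, map to $\cB(P^L;\Z_2)$ by augmentation. All the maps among the four complexes respect augmentations. For $\tau$ this is the oddness statement in Proposition \ref{prop:compatible}. The augmentation of $\cB(P^L;C(\cZ_c))$ is a quasi-isomorphism, because each $\cZ_c$ is contractible.

These statements remain true after taking quotients by the subcomplexes with $L=\eps$. So two classes of the second and fourth complexes that agree in the middle complex have the same image in the homology of
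$$\cB(P^L;C(\cZ_c))\big/\cB(P^\eps;C(\cZ_c)).$$
Mapping this quotient to $C(\cZ,\cZ_\circ)$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sweepout}]
We have $L>\eps$, since otherwise the whole family is mapped into $\cZ_\circ$. The sweepout defines a map $(X,X_0)\to(\Lambda^L_G,\Lambda^\eps_G)$. Hence there is a class $x\in H_p^G(\Lambda^L,\Lambda^\eps;\Z_2)$ with $\langle\alpha^p,\chi_*x\rangle=1$. By Proposition \ref{prop:colour}, $\langle\alpha^p,\chi_*Tx\rangle=1$. A relative singular cycle representing $Tx$ gives a map from a finite polyhedral pair to $(\Pi^L,\Pi^\eps)$. This is the required $p$-sweepout.
\end{proof}

\section{Applications to simple closed geodesics}\label{sec:applications}

Assume now that $M$ is orientable. Let $\widehat\Lambda$ be the Hilbert manifold of $H^1$ loops, with energy $E(\gamma)=\int_0^1|\gamma'|^2$. For this space only, the superscript refers to energy: $\widehat\Lambda^L=\{E<L^2\}$. We use two standard facts.

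First, the smooth loops in $\widehat\Lambda^L$ lie in $\Lambda^L$, and their inclusion into $\widehat\Lambda^L$ is a weak equivalence \cite{Pa2}. Second, the negative gradient flow of $E$ is $G$-equivariant and has the following deformation property \cite[Chapter 1]{Kl}. For $\ell>0$ and any neighbourhood $\mathcal N$ of the set of closed geodesics of length $\ell$, there is $\eta>0$ such that the time-one map takes $\widehat\Lambda^{\ell+\eta}\setminus\mathcal N$ into $\widehat\Lambda^{\ell-\eta}$.

This flow can create self-intersections, but $T$ removes them on the level of homology. The next lemma thus takes the place of a shortening process for embedded curves.

\begin{lemma}\label{lem:shorten}
Let $\ell>\eps$. Let $\mathcal N\subset\widehat\Lambda\setminus\widehat\Lambda^\eps$ be a $G$-invariant open set, possibly empty, that contains all simple closed geodesics of length $\ell$. Then there is $\eta\in(0,\ell-\eps)$ with the following property. If $Y$ is the set of curves in $\Pi^{\ell+\eta}$ whose constant speed parametrizations lie outside $\mathcal N$, then the image of $H_*(Y,\Pi^\eps;\Gamma)$ in $H_*(\Pi^{\ell+\eta},\Pi^\eps;\Gamma)$ is contained in the image of $H_*(\Pi^{\ell-\eta},\Pi^\eps;\Gamma)$.
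\end{lemma}

\begin{proof}
A closed geodesic that is not simple either has a transverse self-intersection or covers a simple closed geodesic $m\ge2$ times. In the first case every uniformly close loop has a self-intersection. In the second case a close loop winds $m$ times around an annulus, and so again is not simple. Hence all nonsimple closed geodesics lie in the interior $\mathcal N'\subset\widehat\Lambda$ of the set of noninjective loops.

Choose $\eta<\ell-\eps$ by the deformation property for $\mathcal N\cup\mathcal N'$. The constant speed parametrizations of the curves in $Y$ avoid this set. The flow therefore carries them equivariantly into $\widehat\Lambda^{\ell-\eta}$, and it preserves $\widehat\Lambda^\eps$ and $\widehat\Lambda^{\ell+\eta}$. Let $y\in H_*(\Pi^{\ell+\eta},\Pi^\eps;\Gamma)$ come from $(Y,\Pi^\eps)$. By the first fact above, $\iota(y)$ comes from $H^G_*(\Lambda^{\ell-\eta},\Lambda^\eps;\Gamma)$. By naturality, $y=T\iota(y)$ comes from $H_*(\Pi^{\ell-\eta},\Pi^\eps;\Gamma)$.
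\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Theorem \ref{thm:sweepout} gives $W_p=\ell_p$. Denote this number by $\ell$. It is finite because of the family \eqref{eq:circles}, and $\ell\ge2\eps$. The class $\alpha^p$ is nonzero in $H^p(\Pi^L,\Pi^\eps;\Z_2)$ for $L>\ell$ and is zero for $\eps<L<\ell$. If there were no simple closed geodesic of length $\ell$, this would contradict Lemma \ref{lem:shorten} with $\mathcal N=\emptyset$.

Suppose that there are only finitely many simple closed geodesics of length $\ell$. Their colourings form a finite subset of $\cZ$. Choose an open neighbourhood $\mathcal V$ of this set over which the double cover is trivial, and a smaller open neighbourhood $\mathcal V'$ with closure in $\mathcal V$. Apply Lemma \ref{lem:shorten} to
$$\mathcal N=\{\gamma\in\widehat\Lambda:\ \chi(\gamma)\in\mathcal V',\ E(\gamma)>\eps^2\}.$$
It shows that $\alpha^p$ vanishes on $(Y,\Pi^\eps)$, and so lifts to $H^p(\Pi^{\ell+\eta},Y;\Z_2)$. Let $V=\Pi^{\ell+\eta}\cap\chi^{-1}(\mathcal V)$. As an absolute class, $\alpha$ vanishes on $V$, and so lifts to $H^1(\Pi^{\ell+\eta},V;\Z_2)$. The interiors of $Y$ and $V$ cover $\Pi^{\ell+\eta}$. Hence $\alpha^{p+1}=0$ in $H^{p+1}(\Pi^{\ell+\eta},\Pi^\eps;\Z_2)$, and $W_{p+1}=\ell_{p+1}\ge\ell+\eta>W_p$.
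\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:levels}]
Neither $\iota$ nor $T$ increases levels, and $T\iota(x)=x$. So $x$ and $\iota(x)$ have the same level $\ell$, and $\ell\ge2\eps$. If no simple closed geodesic had length $\ell$, then Lemma \ref{lem:shorten} with $\mathcal N=\emptyset$ would show that $x$ has level less than $\ell$.

Now let $M=S^2$. The involution in \eqref{eq:circles} preserves orientation, so the round circles define a class $x\in H_3(\Pi,\Pi^\eps;\Q)$. It is nonzero, because sending a short curve to its centre of mass takes $\partial x$ to a fundamental class of $S^2$. The oriented round circles form the double cover $S^2\times[-t_0,t_0]$ of $X$. Let $\widetilde x\in H_3^{S^1}(\Lambda,\Lambda^\eps;\Q)$ be their class. Its image in $G$-equivariant homology is $2\iota(x)$, so its level is at least that of $x$. Conversely, taking both orientations of every curve in a representative of $x$ gives a representative of $\widetilde x$. So $\widetilde x$ and $x$ have the same level.
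\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lipschitz}]
For $A\in\cM$ let $f_*A$ be the set of points with an odd number of preimages in $A$. By the area formula, $f_*$ is continuous and takes sets of small area to sets of small area. It commutes with complementation because $f$ has odd degree. If a smooth loop $\gamma$ is filled by a smooth map of a disc, then the points covered an odd number of times form one of the two colour classes of $\gamma$. Composing the filling with $f$ shows that $f_*$ takes the colour classes of $\gamma$ to those of $f\circ\gamma$.

Let $L>\ell_p(S^2,g)$, and let $\{\gamma_x\}$ be a $p$-sweepout of $(S^2,g)$ by simple curves of length less than $L$. By Lemma \ref{lem:small} we may assume that the curves over $X_0$ are as short as we like. Then $f_*$ identifies the double covers of $X$ defined by $\{\gamma_x\}$ and by $\{f\circ\gamma_x\}$, together with their trivializations over $X_0$. Thus $\{f\circ\gamma_x\}$ is a $p$-sweepout of $(S^2,h)$ by curves of length less than $\lambda L$. Theorem \ref{thm:sweepout} gives $\ell_p(S^2,h)\le\lambda L$.
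\end{proof}

\end{document}
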